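# The Picard variety of a proper rigid space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Picard functor of a proper rigid space is representable, over every non-archimedean field. For a smooth proper space over a perfect field, we prove that the reduced identity component becomes an extension of an abeloid variety by a torus after a finite field extension. No semistable model is assumed, and the valuation need not be discrete.

## 1. Introduction

Let $k$ be complete for a nontrivial non-archimedean absolute value, and let $X$ be a proper rigid space over $k$. The Picard functor $\mathbf{Pic}_X$ is the étale sheafification of $S\mapsto \operatorname{Pic}(X\times S)$. An *abeloid variety* is a smooth connected proper rigid group. A *semi-abeloid variety* is an extension of an abeloid variety by a torus.

For smooth $X$, it is expected that $\mathbf{Pic}_X$ is representable and has semi-abeloid identity component. Both questions are stated in the introduction of Heuer [He1]. The best previous results known to me for non-algebraic $X$ are these.

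* Hartl and Lütkebohmert [HL] proved both statements, on smooth test spaces, when $k$ is discretely valued and $X$ has a strictly semistable formal model. Such models are not known to exist in general in positive residue characteristic, even after a field extension. The case of abeloid $X$ is due to Bosch and Lütkebohmert.
* Warner's thesis [Wa] obtains representability in characteristic zero from an Artin criterion. It does not describe the identity component.
* Li [Li] proved that the identity component of the Picard variety is proper when $X$ has a formal model with projective special fibre.
* Heuer [He2] represented the topological $p$-torsion subfunctor over complete algebraically closed extensions of $\mathbb Q_p$ and determined its structure.

**Theorem A.** *For every $k$ and every proper $X$, the functor $\mathbf{Pic}_X$ is represented by a separated, partially proper rigid group $P$. Its formation commutes with complete extensions of $k$.*

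**Theorem B.** *Let $k$ be perfect, let $X$ be smooth and proper, and put $G=(P^0)_{\rm red}$. After a finite extension of $k$ there is an exact sequence*
$$1\to \mathbb G_m^{\,s}\to G\to A\to 1$$
*with $A$ abeloid. The integer $s$ is at most the first Betti number of the Berkovich space of $X$ over a completed algebraic closure of $k$.*

In characteristic zero $P$ is reduced by Cartier's theorem, so $G=P^0$.

The main new result is Theorem B. It removes both the semistability and the discreteness hypotheses from the structure theorem of [HL]. Theorem A extends representability to all characteristics, and its proof is independent of [Wa]. Finite generation of the Néron–Severi group is not treated here.

**Method.** We use Douady's method [Do], in the form that Caputo [Ca] applies to logarithmic complex spaces. One takes an object apart into local pieces and gluing data, forms the Banach analytic space of all such *puzzles*, and then cuts it down to finite dimension. As in Caputo's log puzzles, our gluing data are units, taken modulo rescaling of the pieces.

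We centre the puzzles on pieces that fit together only approximately. This gives charts over $k$ that reach every non-classical point and have no boundary. The absence of boundary is needed both to form the quotient in Theorem A and to run a maximum principle in Theorem B.

As in [HL], we then split a line bundle into a multiplicative part and a formal part. In place of a semistable model we use norms from a semistable étale cover.

### Conventions and cited results

We work with strictly analytic Berkovich spaces. *Smooth* and *étale* include the absence of boundary. Separated boundaryless spaces correspond to partially proper rigid spaces. We write $\mathbb D^n$ for the closed unit polydisc.

We use freely Kiehl's finiteness and proper mapping theorems, the results of [BGR], and formal models and flattening [BL]. We also use the following theorems. Others are stated where they are needed.

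* **(CT)** [CT, Thm. 1.2.2]. Let $R\subset U\times U$ be an étale equivalence relation that is a closed subspace. Then $U/R$ exists and is separated. It is good and strictly analytic if $U$ is.
* **(T)** [Te]. A compact quasi-smooth space over an algebraically closed field has a surjective quasi-étale cover by the generic fibre of a quasi-compact strictly semistable formal scheme.
* **(B1)** [Be2, Thm. 9.1]. A smooth space over an algebraically closed field has a basis of open sets that are contractible after every complete field extension.
* **(B2)** [Be1, 3.6.1, 3.7.2]. Each point of a smooth curve over an algebraically closed field has a neighbourhood obtained from a projective curve with good reduction by removing closed discs from finitely many distinct residue classes. A smooth relative curve has geometrically connected fibres after étale localization on source and base.
* **(PBC)** Proper base change holds for the sheaf $\mu_\ell$ when $\ell\ne\operatorname{char}k$. See [BH] in characteristic zero, and [Be1, §7.7] when $\ell$ is invertible in the residue field.

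## 2. Puzzles and their finite-dimensional reduction

Fix a finite affinoid cover $(U_i)$ of $X$. Let $(C^\bullet,d)$ be the ordered Čech complex of $\mathcal O_X$, and let $\delta$ be the multiplicative coboundary.

The $C^j$ are Banach spaces of countable type and the cohomology is finite-dimensional. Hence there are decompositions into closed subspaces
$$C^j=B^j\oplus H^j\oplus D^j,\qquad \ker d=B^j\oplus H^j,\qquad d:D^j\xrightarrow{\sim}B^{j+1},$$
with $\dim H^j<\infty$. Choose equivalent norms so that these sums are orthogonal, the summands have orthonormal bases, and the displayed isomorphisms are isometries.

Let $A$ be an affinoid algebra over a complete extension of $k$, and put $C^j_A=C^j\widehat\otimes_k A$. Call an element of $C^j_A$ *small* if its norm at every point of $\mathcal M(A)$ is less than $\varepsilon$. The next lemma fixes $\varepsilon$.

**Lemma 2.1.** *For sufficiently small $\varepsilon>0$, the following hold for all $A$, compatibly with base change.*

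(a) *If $u-1\in C^1_A$ is small, then $u=\delta(1+a)\,(1+v)$ for unique small elements $a\in D^0_A$ and $v\in(H^1\oplus D^1)_A$. When $A$ is a field, $v$ depends continuously on $u$.*

(b) *If $\eta\in H^1_A$ and $c-1\in C^2_A$ are small, there is a unique small $w\in D^1_A$ such that $\delta(1+\eta+w)-c$ has zero $B^2$-component.*

We call $v$ in (a) the *normal form* of $u$.

*Proof.* Multiplication and restriction of cochains are bounded independently of $A$ and of its algebra norm. The linear parts of the two equations are the bijective isometries $(a,v)\mapsto da+v$ and $w\mapsto dw$. Choose $\varepsilon$ so that the higher-order terms have Lipschitz constant at most $1/2$ on the $\varepsilon$-balls. The contraction principle gives existence, uniqueness and continuity on these balls.

Finitely many small elements lie in the open $\varepsilon$-balls for some equivalent algebra norm on $A$. Indeed, their coordinates tend to zero and have spectral radius less than $\varepsilon$. So only finitely many coordinates have to be adjoined to a presentation of $A$, as generators of radius less than $\varepsilon$. ∎

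A *frame* consists of:

* an open subset $W$ of an affine space over $k$;
* line bundles $L_i$ on $U_i\times W$;
* isomorphisms $g_{ij}:L_j\to L_i$ on the overlaps, for $i<j$, such that $g_{il}=c_{ijl}\,g_{ij}g_{jl}$ with $c-1$ small.

A *puzzle* over $S$ is a pair $(t,v)$, where $t:S\to W$ is a morphism and $v$ is a small $1$-cochain with $\delta(1+v)=t^*c$. The maps $(1+v_{ij})\,t^*g_{ij}$ then glue the $t^*L_i$ to a line bundle on $X\times S$.

By Lemma 2.1(a), every puzzle gives the same bundle as a *reduced* puzzle, meaning one with $v\in H^1\oplus D^1$. By Lemma 2.1(b), a reduced puzzle has $v=\eta+w(t,\eta)$. The coordinates of $\delta(1+\eta+w(t,\eta))-c(t)$ generate a coherent ideal, because affinoid algebras are noetherian. So the reduced puzzles are represented by a closed subspace
$$V\subset W\times\{\eta\in H^1:\|\eta\|<\varepsilon\}.$$
We call $V$ the *chart* of the frame. It is separated and boundaryless, and $X\times V$ carries a line bundle $\mathcal L$.

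**Lemma 2.2.** *Let $K/k$ be a complete extension. Every line bundle $L$ on $X_K$ is the fibre of $\mathcal L$ at a $K$-point of some chart.*

*Proof.* Write each $L|_{U_{i,K}}$ as a direct summand of a free module. Then $L$ is described by square matrices $\gamma^0_{ij}$ over $(U_i\cap U_j)_K$ with $\gamma^0_{ij}\gamma^0_{jl}=\gamma^0_{il}$ for all $i,j,l$. The $\gamma^0_{ii}$ are the idempotents. Below, the constants in $O(\theta)$ depend only on the cover and on $\gamma^0$.

Given a small $\theta>0$, choose a finite-dimensional $k$-space $E$ of matrix tuples defined over $k$, and $\tau\in E\otimes K$ with $\|\tau-\gamma^0\|<\theta$. Let $\gamma$ be the tautological tuple over the affine space $E$. On an open neighbourhood $W$ of the image of $\tau$ we have, pointwise,
$$\gamma=O(1),\qquad \gamma_{ij}\gamma_{jl}-\gamma_{il}=O(\theta).$$

The iteration $e\mapsto3e^2-2e^3$, started at $\gamma_{ii}$, converges over $W$ to an idempotent $e_i=\gamma_{ii}+O(\theta)$. Let $L_i$ be its image. The map
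$$e_i(\tau)\gamma^0_{ii}:L|_{U_{i,K}}\to L_{i,\tau}\tag{1}$$
is an isomorphism, since the two idempotents are close. After shrinking $W$, each $L_i$ therefore has rank one.

Put $g_{ij}=e_i\gamma_{ij}e_j$. Since $g_{ij}g_{ji}=e_i+O(\theta)$, these are isomorphisms with bounded inverses. Taking traces gives $c=1+O(\theta)$. Under (1), the transition maps of $L$ become $u_{ij}g_{ij}(\tau)$ with $u=1+O(\theta)$. For small $\theta$ we thus have a frame and a puzzle giving $L$. Take its normal form. ∎

## 3. Proof of Theorem A

**Lemma 3.1.** *Let $L$ be a line bundle on $X\times S$, where $S=\mathcal M(A)$. There is a closed subspace $Z\subset S$ with the following property. A morphism $S'\to S$, over any complete extension of $k$, factors through $Z$ if and only if $L_{S'}$ is trivial locally on $S'$.*

*Proof.* The Čech complex of $L$ is a bounded complex of projective Banach $A$-modules with finite cohomology. It is therefore homotopy equivalent to a bounded complex of finite projective modules in nonnegative degrees. So there is a finite $A$-module $Q$ with
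$$H^0(L\otimes N)=\operatorname{Hom}_A(Q,N)$$
for finite modules $N$, compatibly with base change.

If $L_{S'}$ is locally trivial, then $Q_{S'}$ is locally free of rank $h^0(X,\mathcal O_X)$. By Fitting ideals, the latter condition defines a Zariski open subspace $S_1$ of a closed subspace $S_2\subset S$.

Choose finitely many generators of $H^0(X\times S_2,L)$. They span $H^0(L_s)$ for each $s\in S_1$. If $L_s$ is trivial, its nowhere vanishing sections form a nonempty Zariski open set. Since $k$ is infinite, some $k$-linear combination of the generators then vanishes nowhere on this fibre. By the proper mapping theorem, it trivializes $L$ over a Zariski neighbourhood of $s$. Hence our functor is represented by a Zariski open subspace $Z\subset S_2$.

It remains to show that $Z$ is closed. It suffices to show that $Z(K)$ is closed in $S(K)$ for the valuation topology, where $K$ is a completed algebraic closure of $k$.

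Let $V_0$ be the chart of the trivial frame, in which $W$ is a point, $L_i=\mathcal O$ and $g_{ij}=1$. Let $Z_0\subset V_0$ be the locally closed locus where $\mathcal L$ is trivial. Its tangent space at the origin is $B^1\cap(H^1\oplus D^1)=0$. So the origin is isolated in $Z_0$.

Suppose that $s_n\in Z(K)$ converge to $s$. Comparing idempotents as in (1) shows that $L_s\cong L_s\otimes L_{s_n}^{-1}$ is represented, for large $n$, by cocycles $u_n\to1$. The normal form of $u_n/u_m$ lies in $Z_0(K)$ and tends to $0$. Hence it is $0$ for all large $n$ and $m$. Letting $m\to\infty$ shows that $u_n$ has normal form $0$. Thus $L_s$ is trivial. ∎

**Lemma 3.2.** *Let $V$ be separated and boundaryless. Let $R\subset V\times V$ be a closed equivalence relation with smooth projections. Then the étale quotient sheaf $V/R$ is a separated boundaryless space, and $V\to V/R$ is smooth and surjective.*

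*Proof.* Call a morphism $\Sigma\to V$ a *slice* if $\Sigma$ is separated and boundaryless and the other projection $\Sigma\times_VR\to V$ is étale. We show that each equivalence class meets a slice.

Let $v\in V(K)$, with $K$ complete and algebraically closed. Choose an affinoid neighbourhood $V'$ of its image, and a closed immersion $V'\to\mathbb D^n$ given by functions defined on a neighbourhood of $V'$. This is possible because $V$ has no boundary. Let $R_v\subset V_K$ be the class of $v$, and let $F$ be the connected component of $R_v\cap V'_K$ through $v$. It is a regular affinoid space, say of dimension $m$.

A linear map $f:\mathbb D^n\to\mathbb D^m$ with sufficiently general reduction is finite on the reduction of $F$. It is then finite on $F$ [BGR, 6.3.5], and hence surjective. The residue field of $k^{\rm sep}$ is infinite, so we can choose $f$ over a finite separable extension $k'\subset K$. After adding a general matrix over the maximal ideal of $k^\circ$, we may also assume that $f|_F$ is étale at $v$.

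The branch locus of $f|_F$ is a proper Zariski closed subset of $\mathbb D^m_K$. It therefore misses some $b\in(k^\circ)^m$.

In the domain of $f$ in $V_{k'}$, take the open set on which $df_1,\dots,df_m$ form a basis of the cotangent bundle along the classes. Let $\Sigma$ be its closed subspace $f=b$. By the Jacobian criterion, $\Sigma$ is a slice. By construction it meets $F$.

Now let $\Sigma$ be a disjoint union of slices that meets all classes. The induced relation on $\Sigma$ is closed and étale, so it has a separated quotient by (CT). This quotient is boundaryless because $\Sigma$ is. It equals $V/R$ because $\Sigma\times_VR\to V$ is an étale cover. Finally, the pullback of $V\to V/R$ to $\Sigma$ is the smooth surjection $\Sigma\times_VR\to\Sigma$. ∎

*Proof of Theorem A.* Let $V$ be the disjoint union of all charts. Let $S$ be affinoid over a complete extension $K$ of $k$, and let $L$ be a line bundle on $X\times S$. By Lemma 3.1, the locus $V_L\subset V\times S$ where $\mathcal L$ and $L$ are locally isomorphic is a closed subspace. So $V_L\to S$ has no boundary. It is surjective by Lemma 2.2.

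To prove that it is smooth, we check the infinitesimal lifting criterion. Let $A'\to A$ be a surjection of finite local $K$-algebras. Let $(t,v)$ be a reduced puzzle over $A$ whose bundle extends to a bundle $L'$ over $A'$.

Lift $t$ to $t'\in W(A')$. The identifications of the pieces lift to isomorphisms $L'|_{U_i}\cong t'^*L_i$, because these modules are projective. This gives a puzzle over $A'$ that lifts $(t,v)$, since smallness depends only on the residue field. By uniqueness in Lemma 2.1(a), its normal form also lifts $v$. Hence $V_L\to S$ is smooth.

In particular, local isomorphism of bundles defines a closed smooth equivalence relation $R$ on $V$. Put $P=V/R$, using Lemma 3.2. Smooth surjections have étale local sections. So every line bundle on $X\times S$ comes étale locally from a map $S\to V$, and this map is unique modulo $R$. Therefore $P_K$ represents $\mathbf{Pic}_{X_K}$ for every $K$. ∎

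## 4. A fixed power of every flat line bundle is bounded

**In Sections 4–6, $k$ is algebraically closed and $X$ is smooth, proper and connected.** Then $G=(P^0)_{\rm red}$ is smooth. Rigidifying along a point of $X$ gives a universal line bundle on $X\times P$.

A *large field* is an algebraically closed complete extension $K/k$ with $|K^\times|=\mathbb R_{>0}$. Every complete extension embeds in a large field.

### Flat metrics

Let $Z$ be a compact reduced space over a large field. A metric on a line bundle is *formal* if there is a finite affinoid cover on which the bundle has generators of norm identically $1$. Equivalently, it is induced by a line bundle on a formal model; see [GM].

After normalizing a model in its generic fibre, its special fibre is reduced. Its structure sheaf then consists of the functions of absolute value at most $1$.

We write $]u[$ for the formal fibre of a closed point $u$ of a model. We need the following standard fact.

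**(F0)** *If $u$ lies in the closure of the reduction of $z\in Z$, then $z$ lies in the closure of $]u[$.*

Indeed, $z$ has an adic specialization centred at $u$, and every compact neighbourhood of $z$ contains that specialization.

Call a formal metric *flat* if its model bundle has degree zero on every complete curve in the special fibre. By the projection formula, this is independent of the model. It is preserved by tensor products, duals and pullbacks. For proper $Z$ it is also preserved by field extension.

**(F1)** *A metric is flat if it is flat on finitely many compact domains $Z_i$ whose interiors cover $Z$.*

Choose a model that carries the metric and on which the $Z_i$ come from open subsets. Given a complete curve in the special fibre, choose $z$ reducing to its generic point. If $z$ is interior to $Z_i$, then (F0) shows that the whole curve lies in the corresponding open subset. So the degree is zero.

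**(F2)** *On a closed annulus with coordinate $z$, possibly of modulus zero, a generator $e$ of a bundle with a flat metric satisfies $\|e\|=\alpha|z|^n$, with $\alpha>0$ and $n\in\mathbb Z$. On a closed disc, $\|e\|$ is constant.*

Take a semistable model that carries the metric. The function $\log\|e\|$ factors through the skeleton, which is a tree, and has integral slopes. By the slope formula, the slopes sum to zero at every non-boundary vertex. The claim follows.

### Flat metrics on semistable models

Let $\mathfrak U$ be strictly semistable over $K^\circ$, with $K$ large. Thus $\mathfrak U$ is locally étale over
$$\operatorname{Spf}K^\circ\langle x_0,\dots,x_n\rangle/(x_0\cdots x_r-\varpi),\qquad \varpi\neq0.$$

**Lemma 4.1.** *Every line bundle $L$ on the generic fibre of $\mathfrak U$ is trivial Zariski locally on $\mathfrak U$.*

*Proof.* We use the known device of approximating $K^\circ$ by regular rings through alterations. Choose a pseudo-uniformizer $\pi$ divisible by $\varpi$. Locally, $\mathfrak U$ is the completion of an algebra $B$ that is étale over $K^\circ[x]/(x_0\cdots x_r-\varpi)$.

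Finite projective modules over $\widehat B[1/\pi]$ descend to $B^h[1/\pi]$, where $B^h$ is the henselization along $\pi$ [GR, §5.4]. After replacing $B$ by an étale algebra with the same completion, $L$ comes from $B[1/\pi]$. All these data descend to a finitely generated subring $R\subset K^\circ$ containing $\varpi$ and $\pi/\varpi$.

By [dJ, Thms. 4.1 and 8.2], $\operatorname{Spec}R$ has a regular alteration on which the zero set of $\pi$ is a strict normal crossings divisor. The $K^\circ$-point lifts to it, because $K$ is algebraically closed and alterations are proper. Replace $\operatorname{Spec}R$ by an affine open subset of the alteration that contains this lift.

Now $\varpi$ is locally a unit times a monomial in the components of that divisor. Hence the descended scheme $\operatorname{Spec}B_R$ is log regular, with boundary $\{\pi=0\}$.

The class group of a local log regular ring is that of its monoid ([Ka, §11]; see also [Is]). In particular, it is generated by boundary components. So the descended bundle is trivial on $(B_R)_{\mathfrak p}[1/\pi]$ for every prime $\mathfrak p$. Spread out these trivializations and pull them back. ∎

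**Lemma 4.2.** *If $L$ has a flat metric, then Zariski locally on $\mathfrak U$ it has a generator of norm identically $1$.*

*Proof.* Let $u$ be a closed point, and choose a generator $e$ near $u$ by Lemma 4.1. Étale maps induce isomorphisms on formal fibres. After renumbering the $x_i$, the formal fibre $]u[$ is therefore an open polydisc, or the product of an open polydisc with
$$\{\,|x_1|,\dots,|x_q|<1,\quad |x_1\cdots x_q|>|\varpi|\,\},\qquad q\le r.$$

Apply (F2) to coordinate discs and annuli. On the $K$-points of $]u[$, the function $\log\|e\|$ depends only on the $\log|x_i|$ for $i\le q$. It is affine with integral slope in each of these variables separately. A separately affine function is locally a polynomial, and its partial derivatives are constant if they are integer-valued. So $\log\|e\|$ is affine with integral slopes.

The functions $x_1,\dots,x_q$ are units on the generic fibre. After multiplying $e$ by a monomial and a constant, we have $\|e\|=1$ on $]u[$.

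Choose a proper modification $\mathfrak U'\to\mathfrak U$ with reduced special fibre that carries the metric. Near a closed point $u'$ above $u$, write $e=fe'$ with $\|e'\|=1$. By (F0), $|f|=1$ at the points corresponding to the irreducible components through $u'$. These points form the Shilov boundary of the generic fibre of a small affine neighbourhood of $u'$. On that generic fibre $|f|\le1$ and $|f^{-1}|\le1$.

Thus $\|e\|=1$ over a neighbourhood of the fibre above $u$. By properness, the same holds over a neighbourhood of $u$. ∎

### Boundedness

For a large field $K$, let $\mathrm{Fl}(K)\subset\operatorname{Pic}(X_K)$ be the subgroup of bundles that admit a flat metric.

**Proposition 4.3.** *Let $k_1$ be a large field. There are an integer $N\geq1$ and a compact set $\Omega\subset P_{k_1}$ such that $L^{N}$ maps into $\Omega$, for every large $K\supset k_1$ and every $L\in\mathrm{Fl}(K)$.*

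*Proof.* **Step 1: the cover.** Work over $k_1$. Let $U\to X$ be a cover given by (T), with strictly semistable model $\mathfrak U$.

An étale map of adic spaces is locally an open immersion followed by a finite étale map [Hu, Lemma 2.2.8]. Dominate these finite maps by Galois covers, and take the Galois translates of the open subsets. We obtain:

* a finite cover of $X$ by connected affinoids $X_i$;
* finite étale surjections $Y_i\to X_i$, of degrees $d_i$;
* finite affinoid covers of the $Y_i$ whose members map to $U$ over $X$.

By flattening [BL], there are a model $\mathfrak X$ of $X$, open subsets $\mathfrak X_i$ with generic fibres $X_i$, and finite models $\mathfrak Y_i\to\mathfrak X_i$ of these surjections. We can arrange that each $\mathfrak Y_i$ is covered by open subsets on which the maps to $U$ extend to $\mathfrak U$. After normalizing, $\mathfrak X$ and the $\mathfrak Y_i$ have reduced special fibres. All these properties persist over $K$. Put $N=\prod d_i$.

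**Step 2: norms.** Give $L\in\mathrm{Fl}(K)$ a flat metric. By Lemma 4.2, its pullback to $Y_{i,K}$ has generators of norm $1$ locally on $\mathfrak Y_{i,K^\circ}$. They define a line bundle on this model.

A line bundle on the source of a finite morphism is trivial locally on the target. So, locally on $\mathfrak X_{i,K^\circ}$, the pullback of $L$ has a single generator of norm $1$. Its norm along $Y_i\to X_i$ is a generator of $L^{d_i}$ of norm $1$.

Hence the metric of $L^N$ is induced by a line bundle $\mathcal N$ on the fixed model $\mathfrak X_{K^\circ}$. By flatness, the reduction of $\mathcal N$ is numerically trivial.

**Step 3: one affinoid family.** The model $\mathfrak X$ is proper and flat. It has a section, and its special fibre is connected and reduced. Let $\pi\in k_1$ be a pseudo-uniformizer. By Artin's theorem [St, Tag 0D2C], the Picard functor of $\mathfrak X/\pi^n$ is an algebraic space $\mathcal P_n$. It is locally of finite presentation and carries a rigidified universal bundle.

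The numerically trivial locus of $\mathcal P_1$ is quasi-compact [SGA6, XIII, §4]. Cover it by an étale map $\operatorname{Spec}R_1\to\mathcal P_1$. This map lifts uniquely to étale maps $\operatorname{Spec}R_n\to\mathcal P_n$.

The ring $R=\varprojlim R_n$ is topologically of finite type. The universal bundles define a morphism $\mathcal M(R[1/\pi])\to P_{k_1}$. Let $\Omega$ be its image.

The rings $K^\circ/\pi^n$ are strictly henselian. So the points of the $\mathcal P_n$ defined by $\mathcal N$ lift compatibly to a homomorphism $R\to K^\circ$. Therefore $L^N$ maps into $\Omega$. ∎

## 5. Every point of $G$ is multiplicative times flat

Put $M=H^1(|X|,\mathbb Z)$. By (B1) and compactness, $M$ is free of finite rank and is unchanged by field extension. Put $T=M\otimes\mathbb G_m$, and define $\operatorname{trop}:T\to M_{\mathbb R}$ by $\log|\cdot|$.

An integral cocycle $(n_{ij})$ and a unit $t$ give a line bundle with transition functions $t^{n_{ij}}$. This defines a homomorphism $\lambda:T\to G$.

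Let $C$ be a smooth curve over a large field $K$. By (B2), each point of $C$ has a neighbourhood $W$ obtained from a projective curve $\overline C$ with smooth model $\mathcal C$ by removing closed discs from $m\ge1$ distinct residue classes. After enlarging these discs slightly, the closure $\overline W$ lies in the interior of a connected affinoid $W'$ contained in both $C$ and $\overline C$.

Let $z_a$ be a coordinate on the $a$-th of these residue classes, centred in the removed disc. Define $\rho_a:W\to\mathbb R$ to be $-\log|z_a|$ on the remaining annulus and $0$ elsewhere. Choose $c_0\in W(K)$ outside these annuli.

**Lemma 5.1.** *Let $L$ be a line bundle on $X_K\times C$. There are $\nu_1,\dots,\nu_m\in M$ with $\sum\nu_a=0$ and the following property. For every large $K'\supset K$ and every $c\in W(K')$, there is $t\in T(K')$ with*
$$L_c\otimes L_{c_0}^{-1}\in\lambda(t)\,\mathrm{Fl}(K'),\qquad \operatorname{trop}(t)=\sum_a\rho_a(c)\nu_a .$$

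*Proof.* The construction is a local form of the Deligne pairing.

**Local divisors.** Let $x\in X_K$, and let $U$ be an affinoid neighbourhood of $x$. Choose a section of $L$ on $U\times W'$ that is not identically zero above $x$. Its zero scheme $Z$ has a finite fibre above $x$.

At the points of this fibre that lie over $\overline W$, the map $Z\to U$ has no boundary. It is therefore finite near these points [Be1, 3.1.10]. After shrinking $U$, there is an open part $D$ of $Z$ that is finite over $U$ and lies over the interior of $W'$. By compactness of $\overline W$, we may assume that $D$ contains $Z\cap(U\times\overline W)$.

Thus $D$ is a relative effective Cartier divisor on $U\times\overline C$, and $L\cong\mathcal O(D)$ on $U\times W$. We may assume that $D$ has constant degree $d$.

**Local metrics.** The divisor $D$ defines a map $U\to\operatorname{Sym}^d\overline C$. The universal divisor $\mathcal D$ on $\operatorname{Sym}^d\mathcal C\times\mathcal C$ gives a formal metric on $\mathcal O(D)$. Hence it gives a metric on $L|_{U\times W}$.

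The induced metric on $L_c\otimes L_{c_0}^{-1}$ is pulled back from $\mathcal O(\mathcal D)_c\otimes\mathcal O(\mathcal D)_{c_0}^{-1}$. The reduction of this bundle is algebraically equivalent to zero. So the induced metric is flat.

**Comparison.** Choose finitely many such $U_i$ whose interiors cover $X_K$, with degrees $d_i$ and metrics $\|\cdot\|_i$. On $(U_i\cap U_j)\times W$ put $\varphi_{ij}=\log(\|\cdot\|_i/\|\cdot\|_j)$.

Fix $x$, and extend scalars to an algebraically closed field over which $x$ is rational. Then $\varphi_{ij}(x,\cdot)$ is the logarithmic norm of an isomorphism $f$ over $W$ between two line bundles defined on $\mathcal C$. Their degrees are $d_i$ and $d_j$.

Off the $m$ residue classes, this norm is constant. On each annulus it is the absolute value of a unit. Hence
$$\varphi_{ij}(x,c)-\varphi_{ij}(x,c_0)=\sum_a n^a_{ij}(x)\rho_a(c),\qquad n^a_{ij}(x)\in\mathbb Z.\tag{2}$$

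Evaluating (2) at a $K$-point of the $a$-th annulus shows that $n^a_{ij}$ is continuous. So it is a locally constant cocycle and defines a class $[n^a]\in M$.

After scaling, $f$ reduces to a rational section on the special fibre of $\mathcal C$. Its divisor is supported at the $m$ marked points, with multiplicities $-n^a_{ij}(x)$. So $\sum_a n^a_{ij}$ equals $d_i-d_j$ up to a fixed sign. This is a coboundary, and therefore $\sum_a[n^a]=0$.

Choose $t_a\in K'^\times$ with $\log|t_a|=\rho_a(c)$. The bundle with transition functions $\prod_a t_a^{n^a_{ij}}$ has local metrics for which its given local generators have norm $1$. Their logarithmic ratios equal the right side of (2), up to a fixed sign. After tensoring with this bundle or its inverse, the local metrics on $L_c\otimes L_{c_0}^{-1}$ glue. The glued metric is flat by (F1). Take $\nu_a=\pm[n^a]$, with the corresponding common sign. ∎

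For a large field $K$, put
$$\Lambda_K=\{\operatorname{trop}(t):t\in T(K),\ \lambda(t)\in\mathrm{Fl}(K)\}.$$
These subgroups of $M_{\mathbb R}$ grow with $K$. **Fix a large field $k_1$ for which the real span $\Lambda_{\mathbb R}$ of $\Lambda_{k_1}$ has maximal dimension.** Then $\Lambda_K\subset\Lambda_{\mathbb R}$ for all large $K\supset k_1$.

Let $\mathcal E\subset G_{k_1}$ be the set of points whose bundle lies in $\lambda(t)\mathrm{Fl}(K)$, for some large $K$ over the residue field of the point and some $t\in T(K)$. Define
$$h:\mathcal E\to M_{\mathbb R}/\Lambda_{\mathbb R},\qquad h=\operatorname{trop}(t)\bmod\Lambda_{\mathbb R}.$$
Comparing two such expressions over a common large field shows that $h$ is well defined.

**Proposition 5.2.** *We have $\mathcal E=G_{k_1}$, and $h$ is bounded on compact sets.*

*Proof.* Let $C\to G_K$ be a morphism from a smooth curve, with $K\supset k_1$ large. By Lemma 5.1, each neighbourhood $W$ either maps entirely into $\mathcal E$ or misses it. In the first case,
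$$h(c)=h(c_0)+\sum_a\rho_a(c)\nu_a \bmod \Lambda_{\mathbb R},\qquad \sum_a\nu_a=0.\tag{3}$$

**The equality.** We claim that the preimage of $\mathcal E$ in any smooth space $Z$ mapping to $G_{k_1}$ is open and closed. We use induction on $\dim Z$; dimension zero is clear.

The claim is étale local on $Z$. By (B2), we may assume that $Z\to Z'$ is a smooth relative curve over a smooth base, with geometrically connected fibres and a section. By the case of curves, a point maps into $\mathcal E$ exactly when the point of the section in its fibre does. The induction hypothesis for $Z'$ proves the claim.

Since $G_{k_1}$ is connected and $1\in\mathcal E$, we get $\mathcal E=G_{k_1}$.

**The bound.** Let $\xi$ be a linear form on $M_{\mathbb R}/\Lambda_{\mathbb R}$. By (3), on a smooth curve the function $\xi h$ is continuous, and it is constant near each local maximum. So its maximum on an affinoid domain of the curve is attained on the boundary.

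Let $n=\dim G$. Every point of $G_{k_1}$ has an affinoid neighbourhood $S$ with a finite map $f:S\to\mathbb D^n$. Since $G$ has no boundary, we can choose $S$ and $f$ so that $f$ extends to a neighbourhood of $S$.

Let $s\in S(K)$, with $K$ large. Near $S_K$, the equations $f_j=f_j(s)$ for $j\ne1$ define a boundaryless curve through $s$. Its normalization is smooth. The part of the normalization above $S_K$ is an affinoid that is finite over $\mathbb D^1$ via $f_1$. So its boundary lies over the Gauss point.

We can therefore move $s$, without decreasing $\xi h$, to a point whose first coordinate is the Gauss point over $K$ and whose other coordinates are unchanged. Enlarge $K$ and repeat this for each coordinate. We reach a point of $S$ over the Gauss point of $\mathbb D^n_{k_1}$.

There are only finitely many such points. Hence $\xi h$ is bounded above on $S$. As $\xi$ is arbitrary, $h$ is bounded on $S$. ∎

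## 6. Divisibility

**Proposition 6.1.** *For every prime $\ell$, the map $[\ell]:G\to G$ is surjective.*

*Proof.* **Step 1: $[\ell]$ is open.** If $\ell\neq\operatorname{char}k$, it is étale.

Suppose that $\ell=p=\operatorname{char}k$. Let $(g_{ij})$ be a cocycle with $g_{ij}^p=f_i/f_j$. The forms $d\log f_i$ glue to a closed global form fixed by the Cartier operator. If this form vanishes, the $f_i$ are $p$-th powers and $(g_{ij})$ is trivial.

This embeds $\operatorname{Pic}(X)[p]$ in the set of Cartier-fixed global forms. Fixed forms that are independent over $\mathbb F_p$ are independent over $k$, so this set is finite.

Thus $[p]$ has zero-dimensional fibres. Since $G$ is smooth, $[p]$ is flat. Being flat and boundaryless with zero-dimensional fibres, it is open [Be1, 3.2.7].

**Step 2: for $K$ large, every $L\in G(K)$ is an $\ell$-th power in $\operatorname{Pic}(X_K)$.**

Suppose that $\ell\neq\operatorname{char}k$. By (PBC), the sheaf $R^2\mathrm{pr}_*\mu_\ell$ for the projection $X_K\times G_K\to G_K$ is constant. The Chern class of the universal bundle is a section that vanishes at the identity. Hence it vanishes everywhere, and the Kummer sequence gives the claim.

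Suppose that $\ell=p=\operatorname{char}k$. Let $\Gamma\subset G(K)$ be the subgroup of bundles that are $p$-th powers in $\operatorname{Pic}(X_K)$. It is open by Step 1. A bundle is a $p$-th power exactly when it has a descent datum for the finite faithfully flat relative Frobenius $X_K\to X_K^{(p)}$.

Let $S=\mathcal M(A)$ be a connected affinoid domain of $G_K$. A descent datum on $L_s$ is a section of $\mathcal Hom(p_1^*L_s,p_2^*L_s)$ on the proper space $X_K\times_{X_K^{(p)}}X_K$. It must restrict to the identity on the diagonal and satisfy the cocycle equation on the triple product.

After inverting a nonzero element $f\in A$, the relevant modules of global sections are free and commute with passage to fibres. Descent data are then parametrized by an affine scheme of finite type over $A[1/f]$. By Chevalley's theorem, $\Gamma\cap S(K)$ either lies in a proper Zariski closed subset or contains a nonempty Zariski open subset.

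If $\Gamma$ meets $S(K)$, the first case is excluded, because $\Gamma$ is open. Every coset of $\Gamma$ that meets $S(K)$ is open too, so it meets that Zariski open subset. Hence $S(K)\subset\Gamma$. Since $G_K$ is connected, $\Gamma=G(K)$.

**Step 3.** Let $G'$ be the open image of $[\ell]:G\to G$. Every component of $P$ contains a $k$-point. By Step 2, $G$ is covered by translates $a^\ell G'$ with $a\in P(k)$. Two such translates that meet have a common $k$-point, and so they are equal. Since $G$ is connected, $G'=G$. ∎

## 7. Proof of Theorem B

After a finite extension, the components of $X$ are geometrically connected, and $P$ is the product of their Picard varieties. So we may assume that $X$ is geometrically connected.

Apply Sections 4–6 over a completed algebraic closure of $k$. The Berkovich space of $X$ over that field is the inverse limit of the spaces $|X_{k'}|$ for $k'/k$ finite. Since $M$ is finitely generated, $\lambda$ is defined over a finite extension. Replace $k$ by this extension. As $k$ is perfect, $G$ is smooth and its formation commutes with field extension. The compactness statements below can be checked over $k_1$.

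Choose a basis of $M$ and a coordinate subtorus $T'\subset T$ such that
$$\operatorname{trop}(T')\oplus\Lambda_{\mathbb R}=M_{\mathbb R}.$$

**The torus.** We have $h(\lambda(t))=\operatorname{trop}(t)\bmod\Lambda_{\mathbb R}$. By Proposition 5.2, the preimage in $T'$ of a compact subset of $G$ has bounded tropicalization. It is closed, and hence compact. Since $T'$ has no boundary, $\lambda|_{T'}$ is a proper morphism.

Its kernel is a closed subgroup of a torus and is proper over $k$, so it is finite. The quotient $T''$ of $T'$ by this kernel is a split torus of dimension at most $\operatorname{rank}M$. The induced map $T''\to G$ is a proper monomorphism, hence a closed immersion.

By Lemma 3.2, the quotient $A=G/T''$ exists. It is a separated, boundaryless, smooth, connected group.

**Compactness of $A$.** Since $\Lambda_{k_1}$ spans $\Lambda_{\mathbb R}$, there is a compact set $\Xi\subset M_{\mathbb R}$ with $\Lambda_{\mathbb R}\subset\Lambda_{k_1}+\Xi$. Take $N$ and $\Omega$ from Proposition 4.3.

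Let $g$ be any point of $G_{k_1}$. By Propositions 6.1 and 5.2, over a suitable large field $K\supset k_1$ we can write
$$g=(\lambda(t)L)^N,\qquad t\in T(K),\quad L\in\mathrm{Fl}(K).$$
Factor $t=t_1t_2t_3$, with $t_1\in T'(K)$, $\lambda(t_2)\in\mathrm{Fl}(K)$ and $\operatorname{trop}(t_3)\in\Xi$. Then
$$g=\lambda(t_1^N)\cdot\lambda(t_3^N)\cdot(\lambda(t_2)L)^N.$$

The first factor is trivial in $A$. The second lies in the compact set $\lambda(\operatorname{trop}^{-1}(N\Xi))$. The third lies in the compact set $\Omega\cap G_{k_1}$.

So $A_{k_1}$ is the continuous image of a compact set, and $A$ is compact. A compact, separated, boundaryless space is proper. Therefore $A$ is abeloid. ∎
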